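\documentclass{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1. }}{\ $\square$\bigskip}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{A sphere theorem for null sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a Lorentzian manifold of dimension $n\geq4$ whose null sectional
curvature is positive and $1/3$-pinched along null geodesics. We prove that its
universal cover is globally hyperbolic, with Cauchy hypersurfaces homeomorphic
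to $\mathbb{S}^{n-1}$. No symmetry, compactness or causality condition is
assumed. Any pinching constant greater than $1/4$ gives global hyperbolicity in
all large dimensions, and here $1/4$ is optimal. The proof compares the volumes
of the parts into which conjugate points divide a null cone.
\end{abstract}

\textbf{keywords} Lorentzian manifolds, null sectional curvature, null cone,
sphere theorem, closed timelike curve.\\

\textbf{msc2020} 53C50, 53C20, 58E10.

\section{Introduction}

The sphere theorem of Rauch, Berger and Klingenberg is the model result of
Riemannian comparison geometry: a complete, simply connected manifold with
sectional curvature in $(1/4,1]$ is homeomorphic to a sphere, see \cite{BS} for
its history. It cannot be carried over literally to Lorentzian manifolds of
dimension at least three, where a two-sided bound forces the sectional curvature
to be constant, \cite{Kul}. A quantity which can be pinched is the null
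sectional curvature, introduced by Harris \cite{Har82}. It measures the focusing
of light, and its isotropy characterizes Robertson-Walker spaces, \cite{Har85}.
Guti\'{e}rrez, Palomo and Romero \cite{GPR} related it to conjugate points and
volume on compact manifolds with a timelike conformal vector field.
Guti\'{e}rrez and Olea \cite{GO} used a transverse vector field, or rigging, to
turn a null hypersurface into a Riemannian manifold. In this way they applied
the Rauch comparison theorem on null cones, and located the first null conjugate
point between the two values predicted by the curvature bounds.

It is natural to ask whether these comparison results lead to a sphere theorem,
as they do in Riemannian geometry. There are two obstacles. First, the affine
parameter of null geodesics is not a distance, so Klingenberg's estimate of the
injectivity radius is not available. Estimates of the null injectivity radius,
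such as \cite{GL}, need a controlled time function in addition to curvature
bounds. Secondly, the Morse theory of light rays \cite{Uhl,GMP} starts from a
causality assumption, whereas positive null sectional curvature is compatible
with closed timelike curves through every point. The closest results known to us
are those of Wylie \cite{Wy} for manifolds with density and of Rademacher
\cite{Rad} for Finsler metrics, where the pinching constant depends on the
density or on the reversibility. Their Lorentzian interpretation is confined to
static or stationary spacetimes.

In this paper we prove a sphere theorem under a hypothesis on null geodesics
alone, Definition \ref{pinched}. It holds, for instance, if the manifold is null
complete and along each null geodesic the null sectional curvatures lie in an
interval $[\delta c,c]$, where $c>0$ may depend on the geodesic. Our main
result, Theorem \ref{sphere}, says that \emph{if $n\geq4$ and $\delta=1/3$, then
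the universal cover is globally hyperbolic and its Cauchy hypersurfaces are
homeomorphic to $\mathbb{S}^{n-1}$.} Thus good causal behaviour is part of the
conclusion. For any $\delta>1/4$ and $n$ large, Theorem \ref{general} still
gives global hyperbolicity, together with the vanishing of the homotopy groups
up to a fixed fraction of the dimension.

In Section \ref{volume} we divide a null cone according to the Morse index of
its generators, and we show that the part of index zero has more volume than the
part of small positive index, Proposition \ref{reflection} and Corollary
\ref{count}. Hence an observer receives, on average, more light rays of the
first kind than of the second. In Section \ref{curves} we establish Morse
inequalities of low degree for light rays without any causality condition,
Proposition \ref{morse}, and we relate the space of causal curves to the
topology of $M$, Proposition \ref{lifting}. In Section \ref{main} we show that a
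closed timelike curve, or a nontrivial homotopy group of low degree, would force
the opposite inequality between the two counts. Counting geodesics by the volume
of the exponential map and comparing with the Morse inequalities is an idea of
Berger and Bott \cite{BB}, who bounded in this way the Betti numbers of pinched
Riemannian manifolds. Here it replaces the injectivity radius estimate.

Section \ref{applications} contains a sphere theorem for magnetic systems and
examples which delimit our results. Both conclusions fail for $n=3$ and for
$\delta=1/4$, and for any $\delta<1/4$ every closed contact manifold carries a
null $\delta$-pinched metric. So the best constant in Theorem \ref{sphere} lies
between $1/4$ and $1/3$. We do not determine it.

\section{Null geodesics and pinching}

\label{review} Throughout, $(M,g)$ is a smooth connected Lorentzian manifold of
dimension $n\geq3$, and $d=n-2$. We refer to \cite{BEE,O} for the standard facts
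recalled here.

Let $u$ be a null vector and $\gamma_{u}(s)=\exp(su)$. A null plane containing
$u$ has the form $\Pi=span(X,u)$, with $X$ unitary and orthogonal to $u$, and
its \emph{null sectional curvature} is $\mathcal{K}_{u}(\Pi)=g(R_{Xu}u,X)$,
where $R_{UV}=[\nabla_{U},\nabla_{V}]-\nabla_{[U,V]}$. Note that
$\mathcal{K}_{\lambda u}=\lambda^{2}\mathcal{K}_{u}$.

\begin{definition}
\label{pinched} Let $0<\delta\leq1$. We say that $(M,g)$ is \emph{null
$\delta$-pinched} if every null vector has a positive multiple $u$, called
\emph{normalized}, such that $\gamma_{u}$ is defined on $[0,2\pi]$ and
\[
\delta\leq\mathcal{K}_{\gamma_{u}^{\prime}(s)}(\Pi)\leq1
\]
for all $s\in[0,2\pi]$ and all null planes $\Pi$ containing
$\gamma_{u}^{\prime}(s)$.
\end{definition}

\begin{remark}
The condition passes to covering spaces. It lets the size of the curvature drift
along a geodesic, and it does not require null completeness. It holds if $M$ is
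null complete and has a timelike conformal vector field $\zeta$ such that
$\delta\leq\mathcal{K}_{u}\leq1$ whenever $g(u,\zeta)=1$, because
$g(\gamma_{u}^{\prime},\zeta)$ is constant.
\end{remark}

The quotient $\gamma_{u}^{\prime\perp}/\gamma_{u}^{\prime}$ is a Euclidean
bundle of rank $d$ along $\gamma_{u}$. In a parallel orthonormal frame, the
tidal force operator is a symmetric matrix $R(s)$ whose quadratic form is the
null sectional curvature. Call $A_{u}$ the solution of
\begin{equation}
A^{\prime\prime}+RA=0,\qquad A(0)=0,\qquad A^{\prime}(0)=I. \label{jacobi}
\end{equation}
The \emph{index} of the segment $\gamma_{u}|_{[0,s]}$ is
\[
\ind(u,s)=\sum_{0<s^{\prime}<s}\dim\ker A_{u}(s^{\prime}).
\]
By the Morse index theorem, it is the index of the form
$\int|V^{\prime}|^{2}-\langle RV,V\rangle$ on fields vanishing at both ends. So
it does not change if the segment is reversed, and it does not increase on
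passing to a subsegment. The segment is \emph{nondegenerate} if $A_{u}(s)$ is
invertible, and we call it \emph{short} if its index is less than $d$.

We say that $M$ is \emph{focusing} if for each null vector $u$ there is $s>0$ in
the domain of $\gamma_{u}$ with $\ind(u,s)\geq d$. The fields $V=\sin(s/2)e$,
$e\in\mathbb{R}^{d}$, show that a null $\delta$-pinched manifold with
$\delta>1/4$ is focusing.

\begin{lemma}
\label{compact} Suppose that $M$ is focusing and $Q\subset M$ is compact. The
null vectors $u$ at points of $Q$ such that $\gamma_{u}|_{[0,1]}$ is defined and
short lie in a compact subset of the domain of $\exp$.
\end{lemma}

\begin{proof}
The null vectors in the domain of $\exp$ with $\ind(u,1)\geq d$ form an open set
of null vectors which meets every null half-line. So it has a compact subset $C$
which meets every null half-line over $Q$. The vectors in the statement belong
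to $[0,1]\cdot C$.
\end{proof}

\section{Volume of a null cone beyond its conjugate points}

\label{volume} In this section $1/4<\delta\leq1/3$, and we write
\[
\omega=\sqrt{\delta},\qquad\tau=\frac{\pi}{\omega}<2\pi,\qquad
\sn(s)=\frac{\sin\omega s}{\omega}.
\]
Volume comparison theorems usually stop at the first conjugate point. To go past
it, we reduce Equation (\ref{jacobi}) to scalar equations.

\begin{lemma}
\label{diagonal} Let $R$ be an analytic family of symmetric $d\times d$ matrices
on $[0,2\pi]$ with $\delta I\leq R\leq I$, and let $A$ solve (\ref{jacobi}).
There are functions $\kappa_{1},\ldots,\kappa_{d}$ with values in $[\delta,1]$
such that the solutions of $f_{j}^{\prime\prime}+\kappa_{j}f_{j}=0$,
$f_{j}(0)=0$, $f_{j}^{\prime}(0)=1$ satisfy
\[
|\det A|=\prod_{j}|f_{j}|,\qquad\dim\ker A(s)=\#\{j:f_{j}(s)=0\}.
\]
\end{lemma}

\begin{proof}
We use the matrix form of the Pr\"{u}fer transformation. Put
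$W_{\pm}=A^{\prime}\pm iA$. Since $A^{T}A^{\prime}$ is symmetric,
$W_{\pm}^{\ast}W_{\pm}=A^{\prime T}A^{\prime}+A^{T}A$, which is positive
definite. Hence $U=W_{+}W_{-}^{-1}$ is unitary, and $U(0)=I$. By Rellich's
theorem \cite[Chapter II]{Kato}, the analytic family $U$ has an analytic
orthonormal basis of eigenvectors $e_{j}$. Write the eigenvalues as
$e^{2i\theta_{j}}$, with $\theta_{j}(0)=0$, and put
$\kappa_{j}=\langle Re_{j},e_{j}\rangle$.

From $2iA=W_{+}-W_{-}$ we get
$AW_{\pm}^{-1}e_{j}=e^{\mp i\theta_{j}}\sin\theta_{j}\,e_{j}$. Thus
$|\det A|=|\det W_{+}|\prod|\sin\theta_{j}|$, and $\dim\ker A$ is the number of
$j$ with $\sin\theta_{j}=0$. Moreover, $W_{\pm}^{\prime}=\pm iW_{\pm}+(I-R)A$,
so $G_{\pm}=W_{\pm}^{\prime}W_{\pm}^{-1}$ satisfies
\[
\langle G_{\pm}e_{j},e_{j}\rangle=\pm i+(1-\kappa_{j})e^{\mp i\theta_{j}}
\sin\theta_{j}.
\]
Using $U^{\prime}=G_{+}U-UG_{-}$,
$(e^{2i\theta_{j}})^{\prime}=\langle U^{\prime}e_{j},e_{j}\rangle$ and
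$(\log|\det W_{+}|)^{\prime}=\operatorname{Re}\operatorname{tr}G_{+}$, we obtain
\[
\theta_{j}^{\prime}=1-(1-\kappa_{j})\sin^{2}\theta_{j},\qquad
|\det W_{+}|=\prod_{j}\rho_{j},
\]
where $\rho_{j}(s)=\exp\int_{0}^{s}(1-\kappa_{j})\sin\theta_{j}\cos\theta_{j}$.
Then $f_{j}=\rho_{j}\sin\theta_{j}$ has $f_{j}^{\prime}=\rho_{j}\cos\theta_{j}$
and $f_{j}^{\prime\prime}=-\kappa_{j}f_{j}$.
\end{proof}

\begin{lemma}
\label{scalar} There is $\lambda=\lambda(\delta)\geq1$, with $\lambda(1/3)=1$,
having the following property. If $f^{\prime\prime}+\kappa f=0$ on $[0,2\pi]$,
with $\delta\leq\kappa\leq1$, $f(0)=0$ and $f^{\prime}(0)=1$, then for
$0<r<\tau-\pi$
\[
-a(r)^{-\lambda}\leq\frac{f(\pi+r)}{f(\pi-r)}\leq a(r),\qquad\text{where }
a(r)=\frac{\sn(\pi+r)}{\sn(\pi-r)}\in(0,1).
\]
\end{lemma}

\begin{proof}
By Sturm comparison, $f$ has exactly one zero $z$ in $(0,2\pi)$, it lies in
$[\pi,\tau]$, and $f/\sn$ is nonincreasing on $(0,z)$. This gives the upper
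bound. Moreover,
\[
(\log a)^{\prime}=\frac{\omega\sin2\pi\omega}{\sin^{2}\pi\omega-\sin^{2}\omega
r}\leq-\mu,\qquad\mu=-2\omega\cot\pi\omega>0,
\]
so $a(r)\leq e^{-\mu r}$. For the lower bound we can suppose $z=\pi+h$ with
$0\leq h<r$. Then, again by comparison,
\begin{equation}
|f(\pi+r)|\leq|f^{\prime}(z)|\sn(r-h). \label{after}
\end{equation}
We look for a bound $|f(\pi+r)|\leq b(r)f(\pi-r)$.

Suppose first $r\leq\pi/2$. Since $\kappa\leq1$, we have
$f(\pi-r)\geq|f^{\prime}(z)|\sin(r+h)$. The logarithmic derivative of
$\sn(r-h)/\sin(r+h)$ with respect to $h$ is at most
$-\cot(r-h)-\cot(r+h)\leq0$, so we can take $b(r)=\sn(r)/\sin r$. The function
$\log b$ vanishes at $0$ and has second derivative
$\sin^{-2}r-\sn^{-2}(r)\geq0$. Therefore
\begin{equation}
\log b(r)\leq\frac{2r}{\pi}\log\sn(\pi/2). \label{smallr}
\end{equation}

Suppose now $r>\pi/2$, and let $s_{0}$ be the maximum point of $f$ on $[0,z]$.
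Since $\kappa\leq1$, we have $\pi/2\leq s_{0}\leq z-\pi/2$. On $[s_{0},z]$ it
holds $(f^{2}+f^{\prime2})^{\prime}=2(1-\kappa)ff^{\prime}\leq0$, so
\[
|f^{\prime}(z)|\leq f(s_{0})\leq f(\pi-r)\frac{\sn(s_{0})}{\sn(\pi-r)}.
\]
The function $\sn$ is concave on $[0,\tau]$ and increasing on $[0,\tau/2]$, and
$s_{0}+r-h\leq\tau-\pi/2$. Hence
$\sn(s_{0})\sn(r-h)\leq\sn^{2}(\tau/2-\pi/4)$, and by (\ref{after}) we can take
\[
b(r)=\frac{\cos^{2}(\pi\omega/4)}{\omega^{2}\sn(\pi-r)}.
\]
This is bounded, because $\pi-r>2\pi-\tau>0$. Together with (\ref{smallr}), it
shows that $b(r)\leq e^{Cr}$ on $(0,\tau-\pi)$ for some $C=C(\delta)$, and
$\lambda=\max(1,C/\mu)$ has the required property.

It remains to see that $ab\leq1$ if $\omega=1/\sqrt{3}$. Put
$x=\pi\omega/2=0.906\ldots$ In this case $\mu\geq2\omega(\pi\omega-\pi/2)>0.28$
and $\sn(\pi/2)=\sqrt{3}\sin x<1.37$, so (\ref{smallr}) gives
$\log b(r)<0.21r$. This settles $r\leq\pi/2$. For $r>\pi/2$, the product $ab$ is
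a constant multiple of $\sn(y)/\sn^{2}(\pi-r)$, where $y=\tau-\pi-r$. Since
$r>(2\sqrt{3}-3)\pi$, we have $2y<\pi-r$, and
\[
\frac{1}{\omega}(\log ab)^{\prime}=2\cot\omega(\pi-r)-\cot\omega y
<2\cot2\omega y-\cot\omega y<0.
\]
Thus $ab$ is at most its limit as $r$ decreases to $\pi/2$, which is
\[
\frac{\sqrt{3}\,\cos^{2}(x/2)\sin3x}{\sin^{2}x}
<\frac{1.74\cdot0.81\cdot0.41}{0.62}<1.
\]
\end{proof}

From now on we call
\[
\nu(\delta)=\frac{1}{1+\lambda(\delta)}\leq\frac{1}{2},\qquad
k=\lfloor\nu(\delta)\,d\rfloor.
\]
In particular $\nu(1/3)=1/2$.

\begin{proposition}
\label{reflection} Let $M$ be null $\delta$-pinched and $u$ a normalized null
vector. If $1\leq\ind(u,s)\leq k$, then $\pi<s\leq\tau$ and
\[
|\det A_{u}(s)|\leq\det A_{u}(2\pi-s).
\]
\end{proposition}

\begin{proof}
The index form shows that $\ind(u,s)=0$ for $s\leq\pi$ and $\ind(u,s)\geq d$ for
$s>\tau$. We can suppose that $A_{u}(s)$ is invertible, so that the index is
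stable under uniform approximation of $R$. Replacing $R$ by its Bernstein
polynomials, which obey the same bounds, we can also suppose that it is
analytic. By Lemma \ref{diagonal}, the index $i$ is the number of $j$ with
$f_{j}(s)<0$. Since $i<d$, we have $s<\tau$. Lemma \ref{scalar}, with
$r=s-\pi$, gives
\[
|\det A_{u}(s)|\leq a(r)^{d-i-\lambda i}\det A_{u}(2\pi-s),
\]
and the exponent is nonnegative.
\end{proof}

Now we translate this into a count of light rays. Suppose that $M$ is
time-oriented and let $\ell:\mathbb{R}\rightarrow M$ be a smooth future timelike
curve. A \emph{ray} is a past directed null geodesic segment, up to
parametrization. Given $p\in M$ and an interval $J$, call $m_{i}(p,J)$ the
number of pairs $(t,\gamma)$ such that $t\in J$ and $\gamma$ is a ray of index
$i$ from $\ell(t)$ to $p$. Put $m_{+}=m_{1}+\dots+m_{k}$.

The null vectors $u$ at $\ell(t)$ with $g(u,\ell^{\prime}(t))=1$ form a round
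sphere $S_{t}$ for the metric induced by $g$. We consider the map
$\Psi(t,u,s)=\gamma_{u}(s)$, for $u\in S_{t}$ and $s>0$ in the domain of
$\gamma_{u}$.

\begin{corollary}
\label{count} Let $M$ be time-oriented and null $\delta$-pinched. There are
functions $v_{0},v_{+}\geq0$ on $\mathbb{R}$ and constants $c_{1},c_{2}>0$ such
that
\[
\int_{M}m_{0}(p,J)\,dp=\int_{J}v_{0},\qquad
\int_{M}m_{+}(p,J)\,dp=\int_{J}v_{+}
\]
for every interval $J$, and
\[
v_{+}+c_{1}w\leq v_{0}\leq c_{2}w,\qquad\text{where }
w(t)=\int_{S_{t}}Ric(u,u)^{-\frac{d+1}{2}}du>0.
\]
\end{corollary}

\begin{proof}
Since $\Psi$ is a variation through null geodesics,
$g(\partial_{t}\Psi,\partial_{s}\Psi)$ does not depend on $s$, so it equals $1$.
In the language of \cite{GO}, $\partial_{t}\Psi$ is a rigging for the null cone
of $\ell(t)$ with rigged field $\partial_{s}\Psi$, and the rigged metric has
volume element $|\det A_{u}(s)|\,du\,ds$ off the conjugate points. The Jacobian
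of $\Psi$ is therefore $|\det A_{u}(s)|$. Call $V_{0}(u)$ and $V_{+}(u)$ the
integrals of $|\det A_{u}|$ over the sets of $s$ with $\ind(u,s)=0$ and
$1\leq\ind(u,s)\leq k$. By the area formula, the two identities hold with
$v_{0}(t)=\int_{S_{t}}V_{0}$ and $v_{+}(t)=\int_{S_{t}}V_{+}$.

Let $u$ be normalized. The usual comparison gives $\det A_{u}(s)\geq\sin^{d}s$
on $[0,\pi]$, and $\det A_{u}(s)\leq s^{d}$ up to the first conjugate point. So
$V_{0}(u)\leq\tau^{d+1}$ and, by Proposition \ref{reflection},
\[
V_{0}(u)-V_{+}(u)\geq\int_{0}^{\pi}\det A_{u}-\int_{2\pi-\tau}^{\pi}\det A_{u}
\geq\int_{0}^{2\pi-\tau}\sin^{d}s\,ds>0.
\]
Moreover, $\delta d\leq Ric(u,u)\leq d$. The result follows because $V_{0}$,
$V_{+}$ and $Ric(u,u)^{-(d+1)/2}$ are homogeneous in $u$ of the same degree
$-(d+1)$.
\end{proof}

\section{Deformations of causal curves}

\label{curves} In this section $M$ is time-oriented and focusing, and $n\geq4$.
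It may contain closed timelike curves, so the causal curves between two points
can be arbitrarily long. We get around this by deforming only a piece of bounded
size at one end of each curve.

Take a future timelike vector field $\zeta$ and put $\alpha=g(\zeta,\cdot)$. The
tensor $h=2\alpha\otimes\alpha-g(\zeta,\zeta)g$ is a Riemannian metric, which
changes conformally when $\zeta$ is multiplied by a positive function. So we can
suppose that $h$ is complete, \cite{NO}. The vector field
$Z=-\zeta/g(\zeta,\zeta)$ is $h$-unitary, hence it has a global flow $\Phi_{t}$.

By a \emph{curve} we mean a Lipschitz map $c:[0,|c|]\rightarrow M$, with
$|c|\geq0$, such that $c^{\prime}$ is past causal and $\alpha(c^{\prime})=1$
almost everywhere. Other past causal paths are tacitly reparametrized in this
way. Curves converge if the numbers $|c|$ converge and the maps, extended by
constants, converge uniformly. Restriction and concatenation are continuous. The
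admissible velocities at each point form a compact convex set on which
$h\leq2$. By the Arzel\`{a}-Ascoli theorem and weak convergence of derivatives,
the curves with $|c|\leq\Lambda$ which start in a given compact set form a
compact space. Call $\mathcal{C}$ the space of triples $(q,t,c)$ with
$c(0)=\Phi_{t}(q)$.

Fix a covering of $M$ by convex open sets with convex intersections,
\cite[Chapter 5]{O}, and an integer $N$. Let $\widehat{B}$ be the open set of
$(q,t,x_{1},\ldots,x_{N})\in M\times\mathbb{R}\times M^{N}$ such that, with
$x_{0}=\Phi_{t}(q)$, each pair $x_{j-1},x_{j}$ lies in a member of the covering.
Call $v_{j}^{-}$ and $v_{j}^{+}$ the initial and final velocities of the
geodesic which joins them there in unit time, and put
\[
\sigma_{j}=-g(v_{j}^{-},v_{j}^{-}),\qquad\pr=(q,x_{N}).
\]
The space $B\subset\widehat{B}$ of \emph{polygons} is defined by asking every
$v_{j}^{-}$ to be nonzero and past causal. Near any of its points it is given by
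the inequalities $\sigma_{j}\geq0$. Each polygon determines continuously an
element of $\mathcal{C}$.

Let $\mathcal{H}\subset\mathcal{C}$ be a compact set on which $|c|>0$. For $N$
large, the vertices $x_{j}=c(j|c|/N)$ define a continuous map
$P:\mathcal{H}\rightarrow B$. Replacing a growing initial part of each arc by
its chord, we deform $c$ into $P(c)$ keeping $q$, $t$ and the final point fixed.
If $P(c)$ is a null geodesic, then $c$ is that same geodesic. These facts hold
because in a convex set the chord of a causal curve is causal, and it is null
only if it coincides with the curve, \cite{Min19}.

\begin{lemma}
\label{local} Take $\beta\in B$.

\begin{enumerate}
\item If $\beta$ is not a short null geodesic, it has a neighborhood in $B$ of
the form $Y\times D$, where $D$ is an open ball centered at $0$ and $\pr(y,z)$
depends only on $y$. Moreover, either $D\subset\mathbb{R}$ and $t=t_{0}(y)-z$,
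or $D\subset\mathbb{R}^{d}$ and $t=t_{0}(y)-|z|^{2}$.

\item If $\beta$ is a nondegenerate null geodesic of index $i$, it has a
neighborhood $U$ in its fibre of $\pr|_{B}$ such that
$(U\cap\{t<b\},U\cap\{t<a\})$ has the homology of an $i$-disc relative to its
boundary whenever $a<t(\beta)<b$ and $a$ is close to $t(\beta)$. If $i=0$, then
$t\geq t(\beta)$ on $U$, with equality only at polygons which trace the same
geodesic as $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the fibre of the submersion $\pr:\widehat{B}\rightarrow M\times M$
through $\beta$. A vector tangent to $F$ is given by displacements $X_{j}$ of
the vertices, with $X_{0}=dt\,Z$ and $X_{N}=0$, and
\[
d\sigma_{j}=2g(v_{j}^{-},X_{j-1})-2g(v_{j}^{+},X_{j}).
\]
Since $g(v_{j}^{\pm},Z)\neq0$, displacements proportional to $Z$ show that any
$N$ of the forms $dt,d\sigma_{1},\ldots,d\sigma_{N}$ are independent on $F$. So
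a linear relation between them involves all of them. Moving only $x_{j}$, with
$0<j<N$, we see that such a relation forces $v_{j}^{+}$ and $v_{j+1}^{-}$ to be
proportional.

Suppose that $\beta$ is not a null geodesic. Then some $\sigma_{j}(\beta)$ is
positive, or $\beta$ has a corner. In both cases $t$, $\pr$ and those
$\sigma_{j}$ which vanish at $\beta$ are part of a coordinate system of
$\widehat{B}$. This gives the first normal form.

Suppose that $\beta$ is a null geodesic $\gamma$, affinely parametrized with
$g(\gamma^{\prime}(0),Z)=1$, and call $\Delta_{j}$ the affine length of its
$j$-th side. The energy of broken geodesics parametrized on this fixed partition
is $\mathcal{E}=-\sum\sigma_{j}/2\Delta_{j}$. The first variation formula gives
$d\mathcal{E}=-dt$ on $T_{\beta}F$, that is,
\begin{equation}
dt=\sum_{j}\frac{d\sigma_{j}}{2\Delta_{j}}. \label{multipliers}
\end{equation}
So $\beta$ is a critical point of $t$ on the submanifold
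$F_{0}=F\cap\{\sigma=0\}$. Its Hessian is the restriction of that of
$t+\mathcal{E}$ to $T_{\beta}F_{0}\subset\ker dt$, hence it is the second
variation of energy with fixed ends. The space $T_{\beta}F_{0}$ consists of the
broken Jacobi fields orthogonal to $\gamma$ which vanish at both ends. Those
proportional to $\gamma^{\prime}$ lie in the kernel of the Hessian. They form
the tangent space of the critical manifold obtained by sliding
$x_{1},\ldots,x_{N-1}$ along $\gamma$. On the quotient, the Hessian is the index
form of Section \ref{review} restricted to broken Jacobi fields, so it has the
same index and nullity as that form, \cite[\S 15]{Mil}.

If $\gamma$ is not short, complete $\pr$ and $\sigma$ to a coordinate system of
$\widehat{B}$ with $d$ further coordinates $z$ in which the Hessian is negative
definite. The Morse lemma with parameters gives the second normal form. If
$\gamma$ is nondegenerate, the same lemma gives coordinates on $F$ with
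\[
t=t_{0}(\sigma,y)+|z_{+}|^{2}-|z_{-}|^{2},\qquad z_{-}\in\mathbb{R}^{i},
\]
where $y$ parametrizes the critical manifold. Here $t_{0}(0,y)=t(\beta)$, and
$\partial t_{0}/\partial\sigma_{j}>0$ by (\ref{multipliers}). Take for $U$ the
part $\sigma\geq0$ of a small product of balls. Contracting $\sigma$ and
$z_{+}$, and then $y$, proves point 2.
\end{proof}

The next lemma is a general position argument of the kind used to bound the
index of minimax critical points, \cite{LS}. What matters is that $\varepsilon$
does not depend on the family which is deformed. We fix a distance on $B$.

\begin{lemma}
\label{push} Let $C\subset B$ be a compact set which contains no short null
geodesic, and let $\rho>0$. There is $\varepsilon>0$ with the following
property. Given a finite complex $K$ with $\dim K<d$, a continuous map
$\psi:K\rightarrow B$ and $\epsilon_{0}>0$, there is a homotopy $\psi_{s}$ of
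$\psi$ which preserves $\pr$, moves points less than $\rho$, and satisfies
\[
t\circ\psi_{s}<t\circ\psi+\epsilon_{0}\ \text{ on }K,\qquad
t\circ\psi_{1}\leq t\circ\psi-\varepsilon\ \text{ on }\psi^{-1}(C).
\]
If $K$ is a point, we can achieve $t\circ\psi_{s}\leq t\circ\psi$.
\end{lemma}

\begin{proof}
Cover $C$ by compact sets $C_{1},\ldots,C_{m}$, each contained in a neighborhood
$Y_{j}\times D_{j}$ as in point 1 of Lemma \ref{local}. Take continuous
functions $\chi_{j}:B\rightarrow[0,1]$, compactly supported in
$Y_{j}\times D_{j}$ and equal to $1$ near $C_{j}$. Decreasing $\rho$, we can
suppose $\chi_{j}=1$ within distance $\rho$ of $C_{j}$. Choose $0<\eta<1$ such
that changing $z$ by at most $\eta$ keeps each point of the support of
$\chi_{j}$ in $Y_{j}\times D_{j}$ and moves it less than $\rho/m$.

We deform in $m$ steps. In the $j$-th step, write the current map as $(y,z)$ on
the compact set $K_{j}$ where it takes values in the support of $\chi_{j}$, and
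replace $z$ by
\[
z+s\eta\chi_{j}(y,z)\,e,\qquad0\leq s\leq1.
\]
For the first normal form take $e=1$. For the second one, $\dim K<d$ allows us
to approximate $z:K_{j}\rightarrow\mathbb{R}^{d}$ within any $\epsilon_{1}>0$ by
a continuous map $\overline{z}$ without zeros, and we take
$e=\overline{z}/|\overline{z}|$. Then $\langle z,e\rangle\geq-\epsilon_{1}$. In
both cases $t$ rises by at most $2\eta\epsilon_{1}$ during the step, and at its
end $t$ has dropped by at least $\eta^{2}\chi_{j}^{2}-2\eta\epsilon_{1}$. A
point which starts in $C_{j}$ has $\chi_{j}=1$ when the $j$-th step begins. So
$\varepsilon=\eta^{2}/2$ works if $\epsilon_{1}$ is small enough. If $K$ is a
point, choose a unit vector $e$ with $\langle z,e\rangle\geq0$.
\end{proof}

Fix an orbit $\ell(t)=\Phi_{t}(q_{0})$, which may be periodic. Call $E$ the
space of pairs $(t,c)$ with $c(0)=\ell(t)$, and $\mathrm{ev}:E\rightarrow M$ the
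final point map. Shrinking each curve to its initial point shows that $E$ is
contractible. For $p\in M$ put
\[
\Omega=\Omega_{p}=\mathrm{ev}^{-1}(p),\qquad\Omega^{a}=\Omega\cap\{t<a\},\qquad
r_{i}(a,b)=\dim H_{i}(\Omega^{b},\Omega^{a};\mathbb{F}),
\]
where $\mathbb{F}$ is any field. We call $p$ \emph{generic} if it is a regular
value of $\Psi$ and does not lie on $\ell$. By Sard's theorem, almost every
point is generic. The rays from $\ell$ to such a point are nondegenerate and
isolated. By Lemma \ref{compact}, only finitely many short ones start at times
in a given bounded interval. We call $t$ \emph{critical} if there is a short ray
from $\ell(t)$ to $p$.

\begin{proposition}
\label{morse} Let $p$ be generic, let $a<b$ be noncritical and write
$m_{i}=m_{i}(p,(a,b))$. Then
\[
r_{i}(a,b)\leq m_{i}\ \text{ for }i<d,\qquad
r_{1}(a,b)-r_{0}(a,b)\leq m_{1}-m_{0}.
\]
This also holds for $b=\infty$ if the critical numbers are bounded above.
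\end{proposition}

\begin{proof}
By the exact sequence of a triple, $r_{i}$ and $r_{1}-r_{0}$ are subadditive
under subdivision of the interval. So it is enough to fix $t_{\ast}$ and to
consider $a$ and $b$ close to it, with $a<t_{\ast}<b$ if $t_{\ast}$ is critical.
The last claim then follows by taking a direct limit.

Take a compact interval $J$ with $t_{\ast}$ in its interior and with no critical
number different from $t_{\ast}$. By Lemma \ref{compact}, there is $\Lambda$
such that $|\gamma|<\Lambda$ for every short ray starting on $\ell(J)$. The
\emph{head} of a curve $c$ is its restriction to $[0,\min(|c|,\Lambda)]$. Let
$\mathcal{H}$ be the compact set of $(q_{0},t,c)$ with $t\in J$ such that either
$|c|=\Lambda$, or $|c|\leq\Lambda$ and $c$ ends at $p$. The short null geodesics
in $\mathcal{H}$ are the short rays $\gamma_{1},\ldots,\gamma_{m}$ from
$\ell(t_{\ast})$ to $p$.

Take neighborhoods $U_{j}$ of $P(\gamma_{j})$ as in point 2 of Lemma
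\ref{local}. Choose $\rho>0$ and disjoint open neighborhoods $W_{j}$ of
$\gamma_{j}$ in $\mathcal{H}$ such that $|c|<\Lambda$ and $t$ is interior to $J$
on $\overline{W}_{j}$, and such that $U_{j}$ contains all the polygons of its
fibre within distance $\rho$ of $P(\overline{W}_{j})$. Observe that $W_{j}$ is
an open subset of $\Omega$. Let $\varepsilon$ be given by Lemma \ref{push} for
$C=P(\mathcal{H}\setminus\bigcup W_{j})$, and let $a,b$ be interior to $J$ with
$b-a<\varepsilon$.

A class in $H_{i}(\Omega^{b},\Omega^{a})$, with $i<d$, comes from a map
$\phi:(K,K_{0})\rightarrow(\Omega^{b},\Omega^{a})$ of a pair of finite complexes
with $\dim K\leq i$. Prolonging curves along $\ell$ if necessary, we can suppose
$t\circ\phi\geq\min J$, so that the heads lie in $\mathcal{H}$. Deform the heads
into polygons and then apply Lemma \ref{push} to them, leaving the rest of each
curve untouched. For $\epsilon_{0}$ small this is a homotopy of maps of pairs.
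Call $\phi_{1}$ its final map. The open sets
$O=\{t\circ\phi_{1}<a\}\supset K_{0}$ and $O_{j}=\phi^{-1}(W_{j})$ cover $K$,
and $\phi_{1}$ factors through $U_{j}$ on $O_{j}$. By excision,
$H_{i}(K,O)=\bigoplus H_{i}(O_{j},O_{j}\cap O)$. Hence the groups
$H_{i}(U_{j}\cap\{t<b\},U_{j}\cap\{t<a\})$ generate
$H_{i}(\Omega^{b},\Omega^{a})$, and $r_{i}\leq m_{i}$.

If $\gamma_{j}$ has index zero, Lemma \ref{local} shows that $t>t_{\ast}$ on
$\overline{W}_{j}\setminus\{\gamma_{j}\}$. So $t>b$ on the compact boundary of
$W_{j}$ if $b$ is close to $t_{\ast}$. The path component of $\gamma_{j}$ in
$\Omega^{b}$ is then contained in $W_{j}$ and misses $\Omega^{a}$. Therefore
$r_{0}=m_{0}$, which gives the second inequality.
\end{proof}

\begin{proposition}
\label{lifting} Suppose that $M$ is simply connected and take $p\in M$.

\begin{enumerate}
\item $\Omega_{p}$ is nonempty and path connected.

\item If $1\leq j<d$ and some map $\mathbb{S}^{j+1}\rightarrow M$ represents a
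nonzero class in $H_{j+1}(M;\mathbb{F})$, then
$H_{j}(\Omega_{p};\mathbb{F})\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof $K$ is a finite complex with $\dim K<d$, and $\epsilon_{0}>0$ is
arbitrary. We begin with the following claim. \emph{For each compact
$Q\subset M$ there is $\varepsilon>0$ such that any $\phi:K\rightarrow E$ with
final points in $Q$ has a homotopy $\phi_{s}$ with}
\[
\mathrm{ev}\,\phi_{s}(x)=\Phi_{\theta(x,s)}(\mathrm{ev}\,\phi(x)),\qquad
\theta(x,0)=0,\quad\theta(x,1)=\varepsilon,
\]
\emph{where $\theta$ is continuous, $\theta>-\epsilon_{0}$, and $\theta\geq0$ if
$K$ is a point.}

Indeed, take $\Lambda$ with $|\gamma|<\Lambda$ for all short rays ending in $Q$.
Prolong every curve at its beginning along $\ell$, so that $|c|\geq\Lambda$. The
last piece of size $\Lambda$, run backwards, belongs to the compact set of
future directed curves of size $\Lambda$ which start in $Q$, and this set
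contains no short null geodesic. Deform these pieces into polygons and apply
Lemma \ref{push} for the opposite time orientation. We reach
$\theta\geq\varepsilon$, and adding arcs of orbits of $-Z$ we come back to
$\theta=\varepsilon$. This proves the claim, and shows that it also holds for
any smaller $\varepsilon$.

Now let $G:K\times[0,1]\rightarrow M$ be a homotopy with
$G_{0}=\mathrm{ev}\circ\phi$, and apply the claim to the image $Q$ of $G$. If
$q,q^{\prime}\in Q$ are close enough and $q_{s}$, $0\leq s\leq1$, is the minimal
$h$-geodesic joining them, then $s\mapsto\Phi_{(1-s)\varepsilon}(q_{s})$ is a
past timelike path from $\Phi_{\varepsilon}(q)$ to $q^{\prime}$. Divide $[0,1]$
finely, and on each subinterval use the claim and then add these paths. We
obtain a homotopy $\phi_{s}$ of $\phi$ with
\[
\mathrm{ev}\,\phi_{s}(x)=\Phi_{\theta(x,s)}(\overline{G}(x,s)),\qquad
\theta(x,0)=\theta(x,1)=0,\quad\theta>-\epsilon_{0},
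\]
where $\overline{G}$ is a reparametrized broken geodesic approximation of $G$.
So $\mathrm{ev}\circ\phi_{s}$ is homotopic to $G$ relative to $K\times\{0,1\}$,
and $\overline{G}(x,\cdot)$ is constant if $G(x,\cdot)$ is. We call $\phi_{s}$ a
\emph{lift} of $G$.

Lifting a path from $\ell(0)$ to $p$ shows that $\Omega_{p}\neq\emptyset$. Take
two elements of $\Omega_{p}$. By the claim for a point, we can move them, with
$\theta\geq0$, to curves which end at $p^{\prime}=\Phi_{\varepsilon^{\prime}}(p)$
for some $\varepsilon^{\prime}>0$. Join these by a path $\phi$ in $E$. The loop
$\mathrm{ev}\circ\phi$ has a null homotopy which fixes $p^{\prime}$. Since
$1<d$, we can lift it, with $\epsilon_{0}<\varepsilon^{\prime}$. In this way the
two given elements are joined by a path in $E$ whose final points are
$\Phi_{\theta}(p)$, with $\theta\geq0$ continuous and zero at both ends. Adding
the arcs of orbit from $\Phi_{\theta}(p)$ to $p$, we get a path in $\Omega_{p}$.
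This proves point 1.

For point 2, represent the given class by
$G:\mathbb{S}^{j}\times[0,1]\rightarrow M$ with both ends constant and equal to
$p$, and lift $G$ starting from a constant map. The lift defines a class in
$H_{j+1}(E,\Omega_{p})$ whose image in $H_{j+1}(M,p)$ is not zero. Since $E$ is
contractible, $H_{j+1}(E,\Omega_{p})\cong H_{j}(\Omega_{p})$.
\end{proof}

\section{The sphere theorem}

\label{main} We keep the constants $\nu(\delta)$ and $k$ of Section
\ref{volume}. The assumption $k\geq1$ made below implies $n\geq4$. Recall that a
simply connected Lorentzian manifold is time-orientable.

\begin{proposition}
\label{chronology} Let $M$ be simply connected and null $\delta$-pinched, with
$1/4<\delta\leq1/3$ and $k\geq1$. Then $M$ has no closed timelike curves.
\end{proposition}

\begin{proof}
Otherwise, by smoothing and general position, there is a smooth embedded one. We
can choose $\zeta$ tangent to it, so that it is an orbit $\ell$ of $Z$, of
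period $T$. Take $p$ generic and $a$ noncritical. Write
$\Omega(i)=\Omega^{a+iT}$ and $m_{i}=m_{i}(p,[0,T))$.

The shift $t\mapsto t+T$ is a homeomorphism of $\Omega$ which takes $\Omega(i)$
onto $\Omega(i+1)$. By Proposition \ref{lifting}, $\Omega$ is path connected and
nonempty, so $\Omega(0)\neq\emptyset$. By Proposition \ref{morse}, only finitely
many path components of $\Omega(1)$ miss $\Omega(0)$. Hence there is $i_{0}$
such that every point of $\Omega(1)$ can be joined to $\Omega(0)$ inside
$\Omega(i_{0})$. Shifting and iterating, for $i>i_{0}$ every point of
$\Omega(i-i_{0})$ can be joined to $\Omega(0)$ inside $\Omega(i)$. Therefore
\[
r_{0}(a,a+iT)=r_{0}(a+(i-i_{0})T,a+iT)\leq i_{0}m_{0}.
\]
The second inequality of Proposition \ref{morse} now gives
$i(m_{1}-m_{0})\geq-i_{0}m_{0}$ for all large $i$. Thus $m_{1}\geq m_{0}$ for
almost every $p$. Integrating over $M$ we obtain
$\int_{0}^{T}v_{+}\geq\int_{0}^{T}v_{0}$, which contradicts Corollary
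\ref{count}.
\end{proof}

We use a theorem of Minguzzi \cite{Min09}: a spacetime which is not totally
vicious, and which has no achronal future or past inextendible causal curve, is
globally hyperbolic. We also use that a globally hyperbolic spacetime is
diffeomorphic to $\mathbb{R}\times\Sigma$, where $\Sigma$ is a smooth spacelike
Cauchy hypersurface, \cite{BeSa}.

\begin{theorem}
\label{general} Let $1/4<\delta\leq1/3$ and let $M$ be a null $\delta$-pinched
Lorentzian manifold of dimension $n\geq2+1/\nu(\delta)$. Then the universal
cover of $M$ is globally hyperbolic with compact Cauchy hypersurfaces, and
\[
\pi_{i}(M)=0\qquad\text{for }2\leq i\leq\nu(\delta)(n-2)+1.
\]
\end{theorem}

\begin{proof}
We can suppose that $M$ is simply connected. It is chronological by Proposition
\ref{chronology}. An achronal causal curve is a null geodesic whose segments
have index zero. Since $M$ is focusing, such a curve cannot be inextendible in
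either direction. Hence $M$ is globally hyperbolic. Let $\Sigma$ be a smooth
spacelike Cauchy hypersurface. For $q\in M$, the boundary of $J^{+}(q)$ is a
nonempty closed achronal topological hypersurface, covered by null segments of
index zero starting at $q$. It is compact by Lemma \ref{compact}. As in
Penrose's singularity theorem, its projection to $\Sigma$ along $Z$ has open and
closed image, so $\Sigma$ is compact.

Suppose that the first nontrivial homotopy group of $M$ is $\pi_{j+1}(M)$, with
$1\leq j\leq k$. By the Hurewicz theorem it is isomorphic to
$H_{j+1}(\Sigma;\mathbb{Z})$, which is finitely generated. So point 2 of
Proposition \ref{lifting} applies for a suitable field $\mathbb{F}$. Take an
orbit $\ell$ of $Z$ with $\ell(0)\in\Sigma$. It is a proper map, so by Lemma
\ref{compact} there are finitely many short rays from $\ell$ to a generic point
$p$. We claim that
\begin{equation}
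m_{0}(p,(a,\infty))\leq m_{+}(p,(a,\infty))\qquad\text{for all }
a\in[-\infty,\infty). \label{matching}
\end{equation}
It is enough to consider $a$ finite and noncritical. If
$\Omega^{a}\neq\emptyset$, then $r_{0}(a,\infty)=0$ because $\Omega$ is path
connected, and Proposition \ref{morse} gives $m_{1}\geq m_{0}$. If
$\Omega^{a}=\emptyset$, then $r_{0}=1$ and $r_{j}\geq1$. For $j=1$ we get again
$m_{1}\geq m_{0}$. For $j\geq2$ we get $m_{1}\geq m_{0}-1$ and $m_{j}\geq1$.
This proves (\ref{matching}).

Before integrating (\ref{matching}) over $M$, we must show that the integrals
are finite. Every ray starting at $\ell(t)$ with $t\leq0$ ends in
$J^{-}(\Sigma)$. A short ray which starts at $\ell(t)$ with $t>0$ and ends in
$J^{-}(\Sigma)$ has a short initial segment ending on $\Sigma$. By Lemma
\ref{compact}, this forces $t<T$ for some fixed $T>0$. Integrating
(\ref{matching}) over $J^{-}(\Sigma)$, for $-\infty<a<0$, we obtain
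\[
\int_{a}^{0}v_{0}\leq\int_{a}^{T}v_{+},\qquad\text{hence}\qquad
c_{1}\int_{a}^{0}w\leq\int_{0}^{T}v_{+}.
\]
Thus $w$ is integrable on $(-\infty,0]$. Reversing the time orientation and the
direction of $\ell$ changes $w(t)$ into $w(-t)$, so the same argument shows that
$w$ is integrable on $[0,\infty)$. By Corollary \ref{count},
\[
\int_{\mathbb{R}}v_{+}<\int_{\mathbb{R}}v_{0}<\infty.
\]
But (\ref{matching}) with $a=-\infty$, integrated over $M$, gives
$\int_{\mathbb{R}}v_{0}\leq\int_{\mathbb{R}}v_{+}$, a contradiction.
\end{proof}

\begin{theorem}
\label{sphere} Let $M$ be a null $1/3$-pinched Lorentzian manifold of dimension
$n\geq4$. Then its universal cover is globally hyperbolic and diffeomorphic to
$\mathbb{R}\times\Sigma$, where $\Sigma$ is a Cauchy hypersurface homeomorphic
to $\mathbb{S}^{n-1}$.
\end{theorem}

\begin{proof}
Since $\nu(1/3)=1/2$, Theorem \ref{general} applies for all $n\geq4$. It shows
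that $\Sigma$ is a closed manifold of dimension $n-1$ with $\pi_{i}(\Sigma)=0$
for $i\leq n/2$. By Poincar\'{e} duality and the theorems of Hurewicz and
Whitehead, it is a homotopy sphere. By the solution of the Poincar\'{e}
conjecture \cite{Sm,Fr,MT}, it is homeomorphic to $\mathbb{S}^{n-1}$.
\end{proof}

In dimension four, the universal cover is therefore diffeomorphic to
$\mathbb{R}\times\mathbb{S}^{3}$. In general we make no claim about the smooth
structure of $\Sigma$.

\section{Applications and examples}

\label{applications} A compact Lorentzian manifold always has closed timelike
curves. Under the pinching condition, they all unwind in the universal cover.

\begin{corollary}
\label{closed} Let $M$ be a compact null $1/3$-pinched Lorentzian manifold of
dimension $n\geq4$. Then no closed causal curve is contractible, and a finite
cover of $M$ is homotopy equivalent to $\mathbb{S}^{1}\times\mathbb{S}^{n-1}$.
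\end{corollary}

\begin{proof}
The first claim is immediate from Theorem \ref{sphere}. The universal cover has
two ends, so $\pi_{1}(M)$ has an infinite cyclic subgroup of finite index.
Passing to the square of its generator, we can suppose that the generator acts
trivially on $H_{n-1}(\mathbb{R}\times\Sigma)$, and then it is homotopic to the
identity. The corresponding cover has the homotopy type of its mapping torus.
\end{proof}

Let $(N,g_{N})$ be a Riemannian manifold with a closed $2$-form
$\sigma=g_{N}(\cdot,F\,\cdot)$. The \emph{magnetic sectional curvature} at unit
speed, defined by Assenza \cite{As} for orthonormal $v,w$, is
\begin{equation}
K^{\sigma}(v,w)=K(v,w)-g_{N}((\nabla_{w}F)v,w)+\frac{3}{4}\sigma(v,w)^{2}
+\frac{1}{4}|Fw|^{2}. \label{magnetic}
\end{equation}
Suppose that $M\rightarrow N$ is a principal bundle with one-dimensional fibre
and that $\vartheta$ is a connection form with $d\vartheta=\sigma$. Then
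$g=g_{N}-\vartheta\otimes\vartheta$ is a Lorentzian metric, and the vertical
field $\zeta$ with $\vartheta(\zeta)=1$ is unitary, timelike and Killing. By
O'Neill's formulas, the null sectional curvature of $span(w,\zeta+v)$ with
respect to $\zeta+v$ is $K^{\sigma}(\pm v,w)$, where $v$ and $w$ are lifted
horizontally. The sign is fixed by the conventions and plays no role below.
Since $\vartheta$ is constant along geodesics, $M$ is null complete if $N$ is
complete.

\begin{corollary}
Let $N$ be closed and connected, with $\dim N\geq3$, and suppose that
$0<\max K^{\sigma}<3\min K^{\sigma}$. Then the universal cover of $N$ is
homeomorphic to a sphere, and $\sigma$ has a primitive of norm less than $1$
everywhere. In particular, the unit speed level lies above the Ma\~{n}\'{e}
critical value.
\end{corollary}

\begin{proof}
Suppose first that the class of $\sigma$ is rational. Then there is a circle
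bundle as above, with fibres of suitable length, and Theorem \ref{sphere}
applies to it. Its universal cover fibres over the universal cover
$\widetilde{N}$ of $N$, and the fibres are the orbits of $\zeta$. A smooth
spacelike Cauchy hypersurface is a section, so $\widetilde{N}$ is homeomorphic
to a sphere. The section pulls $\vartheta$ back to a primitive of $\sigma$ of
norm less than $1$, which we can average over the finite group $\pi_{1}(N)$.

In general, the hypothesis persists under $C^{1}$-small perturbations of
$\sigma$, so $\widetilde{N}$ is again a sphere. Then $H^{2}(N;\mathbb{R})=0$ and
the first case applies to $\sigma$ itself.
\end{proof}

\begin{example}
\label{heisenberg} The Heisenberg group is $\mathbb{R}^{2m+1}$ with
\[
g=\sum(dx_{i}^{2}+dy_{i}^{2})-\vartheta_{0}\otimes\vartheta_{0},\qquad
\vartheta_{0}=dz+\frac{1}{2}\sum(x_{i}dy_{i}-y_{i}dx_{i}).
\]
Formula (\ref{magnetic}) gives $K^{\sigma}=\frac{1}{4}+\frac{3}{4}\sigma(v,w)^{2}$.
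So it is null $1/4$-pinched, and null $1$-pinched if $m=1$. It is contractible,
and the circles of radius greater than $2$ about the origin of the
$(x_{1},y_{1})$-plane are timelike. Hence Theorem \ref{sphere} is false for
$n=3$ whatever the pinching constant, and Theorem \ref{general} is false for
$\delta=1/4$ in every odd dimension.

The Lorentzian Berger spheres of \cite{GPR} have $2\leq K^{\sigma}\leq8$, so
they are compact, simply connected and null $1/4$-pinched. The product
$\mathbb{R}\times\mathbb{CP}^{m}$, $m\geq2$, is null $1/4$-pinched and globally
hyperbolic, but its Cauchy hypersurfaces are not spheres.
\end{example}

Below $1/4$ there are far more examples than in Riemannian geometry.

\begin{proposition}
\label{contact} Let $M$ be a closed manifold of dimension at least three with a
contact form $\vartheta$, and let $0<\delta<1/4$. Then $M$ has a null
$\delta$-pinched Lorentzian metric with contractible closed timelike curves.
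\end{proposition}

\begin{proof}
Take a metric $g_{0}$ on $\ker\vartheta$ compatible with $d\vartheta$, extend it
by zero on the Reeb field and put
$g_{\lambda}=\lambda^{2}g_{0}-\lambda^{4}\vartheta\otimes\vartheta$. Around each
point there are Darboux coordinates in which $\vartheta=\vartheta_{0}$, and
$g_{0}$ involves only the $dx_{i}$ and $dy_{i}$ and is Euclidean at the origin.
By compactness, they can be chosen on a fixed ball and with uniform bounds on
the derivatives of $g_{0}$. The pullback of $g_{\lambda}$ by
$(x,y,z)\mapsto(x/\lambda,y/\lambda,z/\lambda^{2})$ converges to the Heisenberg
metric as $\lambda\rightarrow\infty$, smoothly on compact sets and uniformly in
the base point.

Take $4\delta<c<1$ and scale the null vectors at the origin of the Heisenberg
group so that the null sectional curvatures along their geodesics lie in
$[c/4,c]$. For $\lambda$ large, the $g_{\lambda}$-geodesics with the same
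initial vectors are defined on $[0,2\pi]$ and have null sectional curvatures in
$[\delta,1]$. A fixed circle as in Example \ref{heisenberg} remains timelike.
\end{proof}

Every closed almost contact manifold has a contact form, \cite{BEM}. So
Proposition \ref{contact} applies to all closed stably parallelizable manifolds
of odd dimension at least three, and in each odd dimension $n\geq5$ these
realize all finitely presented groups as fundamental groups. By contrast,
Theorem \ref{general} shows that for $\delta>1/4$ and $n$ large, the fundamental
group of a closed null $\delta$-pinched manifold contains $\mathbb{Z}$ with
finite index.

\end{document}
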